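# Compressive Fourier collocation with $O(s\log N+s\log^2 s)$ random points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Brugiapaglia proved that compressive Fourier collocation recovers compressible solutions of periodic diffusion equations from $O(s\log^2 s\log N)$ random points, provided the diffusion coefficient is nearly constant. We prove the same uniform guarantee with $O(s\log N+s\log^2 s)$ points, for every uniformly elliptic $C^1$ coefficient. This order is optimal when $\log N\ge\log^2 s$. The main step is a new restricted isometry theorem, which also improves the best known bound $O(s\log s\log(N/s))$ for the randomly subsampled cyclic Fourier matrix.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$ and $e_\nu(x)=e(\nu\cdot x)$. The letter $C$ denotes absolute constants that may change from line to line.

### 1.1 The method

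Consider $\mathscr Lu:=-\nabla\cdot(a\nabla u)=f$ on $\mathbb T^d$ with $\int u=0$. Here $f\in L^2$ has mean zero and is defined everywhere, and
$$a\in C^1(\mathbb T^d),\qquad \operatorname{Re}a\ge a_0>0,\qquad K:=\|a\|_\infty+\tfrac1{2\pi}\big\||\nabla a|\big\|_\infty. \tag{1}$$

Fix $\Lambda\subset\mathbb Z^d\setminus\{0\}$ with $|\Lambda|=N\ge2$. Put $\Psi_\nu=e_\nu/(4\pi^2|\nu|^2)$ and $u_z=\sum_{\nu\in\Lambda}z_\nu\Psi_\nu$. Let $u_c$ be the Fourier truncation of $u$ to $\Lambda$, and let $\sigma_s(c)_1$ be the $\ell^1$ distance from $c$ to the $s$-sparse vectors.

Draw independent uniform points $x_1,\dots,x_m\in\mathbb T^d$, and set
$$A_{i\nu}=m^{-1/2}\mathscr L\Psi_\nu(x_i),\qquad b_i=m^{-1/2}f(x_i),\qquad \|g\|_{(m)}^2=\frac1m\sum_i|g(x_i)|^2 .$$
The method returns $\hat u=u_{\hat c}$, where $\hat c$ comes from one of two decoders:

- orthogonal matching pursuit (OMP), with selection by normalized columns;
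- quadratically constrained basis pursuit (QCBP), which minimizes $\|z\|_1$ subject to $\|Az-b\|_2\le\tau$.

### 1.2 Previous results

Wang and Brugiapaglia [WB] proved uniform recovery from $m\gtrsim s\log^2s\log N$ points, for hyperbolic crosses $\Lambda$. They require $a$ to be a small perturbation of a constant, and ask whether this can be weakened. Brugiapaglia, Dexter, Karam and Wang [BDKW] treat diffusion–reaction equations with the same sample order and a similar smallness condition. The results for general bounded Riesz systems [BDJR, ABG] also have this order.

The sample count comes from the restricted isometry property (RIP). For subsampled Fourier matrices, work of Candès–Tao, Rudelson–Vershynin, Cheraghchi–Guruswami–Velingker and Bourgain led to the bound $O(s\log^2s\log N)$ of Haviv and Regev [HR]. The best bound I know is
$$O\big(s\log(2s)\log(eN/s)\big), \tag{2}$$
proved for all flat unitary matrices by Burstein, Iosevich and Krause [BIK]. For Walsh–Hadamard matrices, (2) is sharp when $s$ and $N/s$ exceed a fixed power of $\log N$ [BLLMR]. So no argument valid for all bounded orthonormal systems can improve it there. The correct order for the cyclic Fourier matrix is Open Problem 6.1 in [Ban].

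### 1.3 New results

For $1\le s\le N$ put
$$H(s,N)=\log N+\log(2s)\min\{\log(2s),\log(eN/s)\}\ \le\ \log N+\log^2(2s).$$

**Theorem 1.** Assume (1). There are integers $C_1,C_2$, bounded by a fixed polynomial in $K/a_0$, with the following property. If
$$m\ge C_2\,s\,\big(H(s,N)+\log(1/\varepsilon)\big),$$
there is an event $\Omega$ of probability at least $1-\varepsilon$ on which the following holds for all $f$ and all $\tau\ge\|f-\mathscr Lu_c\|_{(m)}$. Every QCBP solution, and the output of $C_1s$ steps of OMP, satisfies
$$\|\Delta(u-\hat u)\|_2\le\|\Delta(u-u_c)\|_2+E,\qquad \|u-\hat u\|_2\le\|u-u_c\|_2+\frac{E}{4\pi^2}, \tag{3}$$
where $E=C_2\big(\sigma_s(c)_1/\sqrt s+\tau/K\big)$. For each fixed $f$, OMP also satisfies
$$\big(\mathbb E\,1_\Omega\|\Delta(u-\hat u)\|_2^2\big)^{1/2}\le C_2\min_{\|z\|_0\le s}\|\Delta(u-u_z)\|_2. \tag{4}$$

Call $(\phi_\nu)_{\nu\in\Lambda}$ a *modulated Fourier system* if
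$$\phi_\nu(x)=e_\nu(x)\sum_k w_{\nu,k}\,\alpha_k(x),$$
where $\alpha$ is measurable and all $w_\nu$ and $\alpha(x)$ lie in the unit ball of $\ell^2$. Here $0\in\Lambda$ is allowed. Write $f_c=\sum c_\nu\phi_\nu$. Then $|\phi_\nu|\le1$, and Parseval's identity gives $\|f_c\|_2\le\|c\|_2$.

**Theorem 2.** Consider any modulated Fourier system with $N\ge2$ frequencies, in any dimension. Let $0<\delta<1$ and
$$m\ge C\delta^{-7}sH(s,N)+C\delta^{-2}s\log(1/\varepsilon).$$
Then with probability at least $1-\varepsilon$,
$$\delta_s:=\sup_{\|c\|_0\le s,\ \|c\|_2\le1}\Big|\|f_c\|_{(m)}^2-\|f_c\|_2^2\Big|\le\delta .$$

**Corollary 3.** Draw $m$ rows independently and uniformly from $(e(jk/N))_{0\le j,k<N}$ and divide by $\sqrt m$. Under the same condition on $m$, with a larger $C$, this matrix has the RIP of order $s$ and constant $\delta$ with probability at least $1-\varepsilon$.

**Proposition 4.** Suppose some $m$ points and some decoder achieve (3), with $\tau=0$, for all $u=u_c$. If $s$ is large in terms of $C_2$, then $m\ge c(C_2)\,s\log(eN/s)$ with $c(C_2)>0$.

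For fixed $\delta$, the count $sH(s,N)$ is never of larger order than (2). It is of strictly smaller order when $s\to\infty$ and $\log N/\log s\to\infty$. For $s\le e^{\sqrt{\log N}}$ it is $O(s\log N)$, which is optimal by Proposition 4. I do not know whether $O(s\log N)$ points suffice for all $s$. The dependence on $\delta$ has not been optimized.

### 1.4 Method and credits

We split each sparse function into pieces of typical height at most about $2^j$. The frequencies of each piece lie in a "container" of size polynomial in $m$. These containers are cheap to describe, and inside them the factor $\log N$ is replaced by $\log m$. The splitting rests on Lemma 5, which fails over $\mathbb F_2^n$.

Several ingredients are borrowed. Radial isotropic position is due to Barthe and Forster [Bar, For], and was applied to linear dependencies in [DSW]. For related work on additive energy and Freiman's lemma, see [MSZ]. Counting sets by Freiman type and dimension follows Green [Gr]. We use Maurey's empirical method, and the frequency hashing familiar from sparse Fourier algorithms. Section 5 is a block version of the entropic descent of [BIK]. The final level-set argument follows [HR, BIK].

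## 2. A moment inequality

**Lemma 5.** Let $U\subset\mathbb Z^h$ be a union of at most $D$ linearly independent sets, and let $F=\sum_{\nu\in U}b_\nu e_\nu$. For every integer $n\ge1$,
$$\|F\|_{2n}^{2n}\le n!\,(4D)^{n-1}\|b\|_2^{2n}.$$

Khintchine's inequality gives a bound with $D^n$. The saving of one factor $D$ is what we need.

*Proof.* Extend $U$ to a multiset $V$ consisting of $D$ bases of $\mathbb R^h$. By Hadamard's inequality, the function
$$B\mapsto\sum_{\nu\in V}\log|B\nu|^2-D\log(\det B)^2$$
is bounded below on $GL_h(\mathbb R)$. Choose $B$ within $D/4$ of the infimum, and put $\hat\nu=B\nu/|B\nu|$.

Suppose a unit vector $y$ had $\sum_V\langle\hat\nu,y\rangle^2>2D$. Replacing $B$ by $(I-\frac12yy^T)^{1/2}B$ would change the function by
$$\sum_V\log\big(1-\tfrac12\langle\hat\nu,y\rangle^2\big)+D\log2<-D+D\log 2<-D/4,$$
which is impossible. By duality,
$$\Big|\sum_Uz_\nu\hat\nu\Big|^2\le2D\sum_U|z_\nu|^2\qquad(z\in\mathbb C^U). \tag{5}$$

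Put $F_t=\sum b_\nu e^{-t|B\nu|^2}e_\nu$ and $\partial=(2\pi)^{-1}B\nabla$, so that $\frac d{dt}F_t=\partial\cdot\partial F_t$. Let $I_n(t)=\int|F_t|^{2n}$. By (5), at every point,
$$|\partial F_t|^2\le2D\sum|b_\nu|^2|B\nu|^2e^{-2t|B\nu|^2}=-DI_1'(t).$$
For $n\ge2$, integration by parts gives
$$-I_n'\le2n(2n-1)\int|F_t|^{2n-2}|\partial F_t|^2\le4n^2D\,(-I_1')\,I_{n-1}.$$
Assume inductively that $I_{n-1}\le(n-1)!(4D)^{n-2}I_1^{n-1}$. Since $0\notin U$, all $I_n$ vanish at infinity. Integrating from $t$ to $\infty$ gives $I_n\le n!(4D)^{n-1}I_1^n$. ∎

## 3. Large spectra have few additive types

For $0<\theta<1$ define
$$\|F\|_{[\theta]}=\sup\Big\{\Big|\int F\bar G\Big|:\ \|G\|_1\le1,\ \|G\|_\infty\le1/\theta\Big\}.$$
This norm is monotone in $|F|$. Hölder's inequality, and testing on level sets, give
$$\|F\|_{[\theta]}\le\theta^{-1/p}\|F\|_p,\qquad \operatorname{vol}\{|F|>\|F\|_{[\theta]}\}\le\theta. \tag{6}$$

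Fix an integer $m\ge2$. A *$q$-average* is a function $g=\frac1q\sum_{i=1}^q\zeta_ie_{\nu_i}$ with $|\zeta_i|=1$ and $\nu_i\in\mathbb Z^d$. For $\lambda\in[0,1]$ put
$$\psi_\lambda(z)=\frac z{|z|}\min\{1,m(|z|-\lambda)_+\},\qquad\psi_\lambda(0)=0.$$
This is $m$-Lipschitz in each of $z$ and $\lambda$.

**Lemma 6.** For every $q$-average $g$ and every $\theta$, some $G=\psi_\lambda\circ g$ satisfies $\|G\|_1\le\theta$ and $\theta^{-1}\int g\bar G\ge\|g\|_{[\theta]}-1/m$.

*Proof.* Take the least $\lambda\in[0,1]$ with $\|G\|_1\le\theta$. By continuity, $\lambda\|G\|_1=\lambda\theta$. Put $h=(|g|-\lambda-1/m)_+$. Then $g\bar G\ge\lambda|G|+h$, while $\|g\|_{[\theta]}\le\lambda+1/m+\theta^{-1}\int h$. ∎

A *Freiman $n$-isomorphism* is a bijection that preserves, in both directions, all relations $t_1+\dots+t_n=t_1'+\dots+t_n'$. Transporting the frequencies of a trigonometric polynomial by such a map preserves its $L^{2n}$ norm. Write $\operatorname{Spec}_\gamma G=\{\nu:|\hat G(\nu)|\ge\gamma\}$.

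**Lemma 7.** Let $q,n\ge1$ and $\gamma=m^{-6}$. There is a family $\mathcal T(q,n)$ of at most $m^{Cqn}$ subsets of $\mathbb Z^d$, each of size at most $4m^{12}$, with the following property. If $g$ is a $q$-average and $G=\psi_\lambda\circ g$, then some $T\in\mathcal T(q,n)$ is Freiman $n$-isomorphic to a subset of $\mathbb Z^d$ containing $\operatorname{Spec}_\gamma G$.

*Proof.* Set
$$\omega=\gamma/20,\qquad\beta=\omega^2,\qquad\rho=\beta^{2n}/(8n),\qquad P=\lceil\beta^{-10n}\rceil.$$
Given $G$, let $\Gamma=\operatorname{Spec}_\beta G$. Write $G=G_1+G_2$, where $G_1$ is the part with frequencies in $\Gamma$. Since $|G|\le1$,
$$|\Gamma|\le\beta^{-2},\qquad\sum_\Gamma|\hat G|\le\beta^{-1},\qquad\|G_2\|_\infty\le2/\beta,\qquad\sum|\hat G_2|^4\le\beta^2.$$

*Restriction to a random grid.* Take independent uniform $y_0,y_1,y_2\in\mathbb T^d$. For $k\in\{1,\dots,P\}^2$ put $y(k)=y_0+k_1y_1+k_2y_2$. Define
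$$\pi(\nu)=(\nu\cdot y_1,\nu\cdot y_2)\in\mathbb T^2,\qquad \mathcal FG(\xi)=P^{-2}\sum_kG(y(k))e(-k\cdot\xi).$$
Let $\|\cdot\|$ be the sup-distance to $0$ in $\mathbb T^2$. For $\nu\ne0$, the point $\pi(\nu)$ is uniform. So with probability at least $3/4$,
$$\|\pi(\nu)\|>2n\rho\quad\text{for every nonzero }\nu\text{ in the sumset }n\Gamma-n\Gamma. \tag{7}$$

The polynomial $(\mathcal FG_2)^2$ has at most $4P^2$ terms. Hence
$$\|\mathcal FG_2\|_\infty^4\le4P^2\|\mathcal FG_2\|_4^4=4P^{-6}\!\!\sum_{k+k'=k''+k'''}\!\!G_2(y(k))G_2(y(k'))\overline{G_2(y(k''))G_2(y(k'''))}.$$
If $k,k',k''$ are not collinear, then $y(k),y(k'),y(k'')$ are independent and uniform, and the summand has mean $\sum|\hat G_2|^4$. At most $2P^5$ triples are collinear. Therefore
$$\mathbb E\|\mathcal FG_2\|_\infty^4\le4\beta^2+128\beta^{-4}/P\le5\beta^2.$$
By Markov's inequality we can fix $y_0,y_1,y_2$ so that (7) holds and $\|\mathcal FG_2\|_\infty\le2\omega$.

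Next,
$$\mathcal FG_1(\xi)=\sum_{\nu\in\Gamma}\hat G(\nu)e_\nu(y_0)D_P(\pi(\nu)-\xi),$$
where the normalized Dirichlet kernel satisfies $D_P(0)=1$ and $|D_P(\xi)|\le\min\{1,(2P\|\xi\|)^{-1}\}$. The terms with $\|\pi(\nu)-\xi\|>\rho$ contribute at most $(2P\rho\beta)^{-1}\le\omega$. By (7), there is at most one other term. Thus:

1. $|\mathcal FG(\pi(\nu))|\ge|\hat G(\nu)|-3\omega$ for all $\nu\in\Gamma$.
2. If $|\mathcal FG(\xi)|>3\omega$, then some $\nu\in\Gamma$ has $\|\pi(\nu)-\xi\|\le\rho$ and $|\hat G(\nu)|\ge|\mathcal FG(\xi)|-3\omega$.

*Classification.* The array $(G(y(k)))_k$ is a function of $3q+1$ numbers in $[0,1]$: the number $\lambda$, the phases of $\zeta_ie_{\nu_i}(y_0)$, and the coordinates of $\pi(\nu_i)$. This function is $20mP$-Lipschitz in the sup norms.

Partition the parameter cube into $m^{Cqn}$ cells of side at most $\omega/(20mP)$. Each $G$, with its fixed grid, falls in one cell. In each occupied cell choose a representative $G^*$, and put $T=\operatorname{Spec}_{\gamma/2}G^*$ into $\mathcal T(q,n)$. By Parseval, $|T|\le4m^{12}$.

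Let $G$ lie in the cell of $G^*$, and use stars for the objects attached to $G^*$. Then $|\mathcal FG-\mathcal F^*G^*|\le\omega$ everywhere. Match $\nu\in\Gamma$ with $\nu^*\in\Gamma^*$ when $\|\pi(\nu)-\pi^*(\nu^*)\|\le\rho$.

By (7), this is a partial bijection. It is a Freiman $n$-isomorphism: a relation on one side gives an element of $n\Gamma-n\Gamma$ (or its starred version) on the other side whose image has norm at most $2n\rho$, and this element vanishes by (7).

By properties 1 and 2, every $\nu$ with $|\hat G(\nu)|>7\omega$ is matched to some $\nu^*$ with $|\widehat{G^*}(\nu^*)|\ge|\hat G(\nu)|-7\omega$. The same holds with the roles reversed. Since $7\omega<\gamma/2$, all of $T$ is matched, and its image contains $\operatorname{Spec}_\gamma G$. ∎

## 4. Containers

In Sections 4–6, fix a modulated Fourier system and $0<\eta\le\eta_0$, where $\eta_0$ is a small absolute constant. Put $\ell=\lceil\log m\rceil$ and $L=\log N+\ell^2$. Assume
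$$m\ge\eta^{-6}s\min\{L,\ \ell\log(eN/s)\}. \tag{8}$$
In particular $s\le\eta^6m$, $\log N\le m$ and $e^{4\ell}\le m^5$.

For $T\in\mathcal T(q,n)$, let $W_T$ be the rational vector space with generators $\bar t$ $(t\in T)$, subject to all relations $t_1+\dots+t_n=t_1'+\dots+t_n'$ that hold in $T$. Every Freiman $n$-isomorphism of $T$ into $\mathbb Z^d$ extends to a linear map $W_T\to\mathbb Q^d$. Applying this to the identity shows that $t\mapsto\bar t$ is itself a Freiman $n$-isomorphism onto its image.

For an integer $r\ge1$, define a family $\mathcal B(r)$ as follows. Choose

- $1\le n\le3\ell$ and $T\in\mathcal T(q,n)$, where $q=\lceil C_0r\ell/n\rceil$ and $C_0$ is a large absolute constant;
- at most $r$ linearly independent generators $\bar t_i$, and values $\nu_i\in\Lambda$.

Let $\Pi$ be the linear map on $\operatorname{span}(\bar t_i)$ with $\Pi\bar t_i=\nu_i$. Put the set
$$\Lambda\cap\{\Pi\bar t:\ t\in T,\ \bar t\in\operatorname{span}(\bar t_i)\}$$
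into $\mathcal B(r)$. Also put all singletons of $\Lambda$ into $\mathcal B(1)$.

Let $\mathcal Q(r)$ consist of all unions $\bigcup B_i$ with $B_i\in\mathcal B(r_i)$ and $\sum r_i=r$. We have $qn\le Cr\ell$, and $r$ has at most $2^r$ compositions. Therefore
$$|\mathcal Q(r)|\le e^{CrL},\qquad |Q|\le4rm^{12}\quad(Q\in\mathcal Q(r)). \tag{9}$$

**Proposition 8.** Let $\|c\|_0\le s$ and $\|c\|_2\le1$. Let $J\ge0$ be least with $4^J\ge s$. There is a partition of $\operatorname{supp}c$ into nonempty sets $S_j$, indexed by some of the integers $0\le j\le J$, and there are numbers $v_j\in\{1/s,2/s,\dots,2\}$ with $\sum v_j\le2$, such that:

- (a) $\|c_{S_j}\|_1\le\sqrt s\,v_j$;
- (b) $S_j\subset Q_j$ for some $Q_j\in\mathcal Q(r_j)$ with $1\le r_j\le32sv_j4^{-j}$;
- (c) the function $f_j=\sum_{\nu\in S_j}c_\nu\phi_\nu$ satisfies
$$\operatorname{vol}\{|f_j|>30\cdot2^j\sqrt{nv_j}\}\le e^{-n}4^{-j}\qquad(n=1,\dots,3\ell).$$

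*Proof.* On $S=\operatorname{supp}c$, put $v(\nu)=\lceil s|c_\nu|^2\rceil/s$ and $v(U)=\sum_{\nu\in U}v(\nu)$. Then
$$v(S)\le2,\qquad|U|\le s\,v(U),\qquad\sum_{\nu\in U}\sqrt{v(\nu)}\le\sqrt s\,v(U).$$
For an integer $D\ge1$, call $R\subset S$ *$D$-tame* if
$$\Big\|\sum_{\nu\in U}b_\nu e_\nu\Big\|_{[e^{-n}/D]}\le20\sqrt{nD\,v(U)} \tag{10}$$
whenever $U\subset R$, $|b_\nu|^2\le v(\nu)$ and $n\in\{1,\dots,3\ell\}$.

**Claim.** If $R$ is not $D$-tame, then $D<s$, and some nonempty $U'\subset R$ lies in a member of $\mathcal B(r)$ with $r\le8s\,v(U')/D$.

Choose an inclusion-minimal $U\subset R$ for which (10) fails, with witnesses $b$ and $n$. Put
$$F=\sum_Ub_\nu e_\nu,\qquad v=v(U),\qquad X=\sqrt{nDv},\qquad\theta=e^{-n}/D.$$
Since $20X<\|b\|_1\le\sqrt s\,v$, we have $400nD<sv$. Thus $D<s$, $\theta\ge e^{-4\ell}\ge m^{-5}$, and $r:=\lceil sv/D\rceil\le2sv/D$. Also $\|b\|_1/m\le X$.

Draw $q=\lceil C_0r\ell/n\rceil$ independent frequencies with probabilities $|b_\nu|/\|b\|_1$, and attach the phases of the corresponding $b_\nu$. This gives a random $q$-average with mean $F/\|b\|_1$. Apply Hoeffding's moment bound at each point and integrate. By (6) with $p=4\ell$, some realization $g$ satisfies
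$$\big\|F-\|b\|_1g\big\|_{[\theta]}\le C\sqrt s\,v\sqrt{\ell/q}\le X,$$
provided $C_0$ is large.

Take $G$ from Lemma 6. For $V\subset U$ put $F_V=\sum_Vb_\nu e_\nu$ and $I(V)=\theta^{-1}|\int F_V\bar G|$. Then $I(V)\le\|F_V\|_{[\theta]}$, and
$$I(U)\ge\|F\|_{[\theta]}-2X-\|b\|_1/m\ge17X.$$

Take $T$ and the isomorphism $\iota$ from Lemma 7. The set $U_0=U\setminus\iota(T)$ avoids $\operatorname{Spec}_\gamma G$, so $I(U_0)\le\gamma\|b\|_1/\theta\le X$.

Identify $U\setminus U_0$ with a subset of $W_T$ through $\iota(t)\mapsto\bar t$. Remove disjoint linearly independent $r$-element subsets for as long as possible, and let $U_1$ be their union. There are at most $|U|/r\le D$ of them. After choosing coordinates in $W_T$ and clearing denominators, Lemma 5 applies to them. The identification is a Freiman $n$-isomorphism, so
$$I(U_1)\le\theta^{-1/(2n)}\|F_{U_1}\|_{2n}\le\sqrt{4enDv}\le4X.$$

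The remainder $U'$ therefore has $I(U')\ge12X$. Either $U'=U$, or (10) holds for $U'$ by minimality. In both cases $v(U')\ge v/4$, so $r\le8sv(U')/D$. Finally, $U'$ has rank less than $r$ in $W_T$. Choosing a basis from $U'$, with its true values in $\Lambda$, shows that $U'$ lies in a member of $\mathcal B(r)$. This proves the claim.

By the claim, $R_J=S$ is $4^J$-tame. Given a $4^j$-tame set $R_j$ with $j\ge1$, repeatedly remove sets $U'$, using $D=4^{j-1}$, until the remainder $R_{j-1}$ is $4^{j-1}$-tame. Put $S_j=R_j\setminus R_{j-1}$, $S_0=R_0$ and $v_j=v(S_j)$, and discard empty pieces. This gives (a) and (b), where $S_0$ is covered by singletons. Each $S_j$ is $4^j$-tame.

For (c), let $\xi_\nu=\sum_kw_{\nu,k}\gamma_k$, with independent standard complex Gaussians $\gamma_k$. Then $\mathbb P(|\xi_\nu|>t)\le e^{-t^2}$, and
$$|f_j(x)|\le\Big\|\sum_{S_j}c_\nu e_\nu(x)w_\nu\Big\|_{\ell^2}=\frac2{\sqrt\pi}\,\mathbb E\Big|\sum_{S_j}c_\nu\xi_\nu e_\nu(x)\Big|.$$
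Write $\xi_\nu=\int_0^\infty\operatorname{sgn}(\xi_\nu)1\{|\xi_\nu|>t\}\,dt$. Apply (10) for each $t$, and then Jensen's inequality:
$$\|f_j\|_{[e^{-n}4^{-j}]}\le\frac{40}{\sqrt\pi}\,2^j\sqrt{nv_j}\int_0^\infty e^{-t^2/2}dt\le30\cdot2^j\sqrt{nv_j}.$$
Now (c) follows from (6). ∎

## 5. Entropic descent in blocks

Let $Z$ be a finite list of points and $\mathcal K=\{k\in\mathbb Z:1/m\le2^k\le m\}$. Consider finitely many *blocks* $f_{c^j}$, with $c^j$ supported in a nonempty set $Q_j\subset\Lambda$. Give them positive weights $A_j\ge2\|c^j\|_1$ with $\sum A_j\le A_*$, and thresholds $k_j\in\mathcal K$. Block $j$ is *active at stage $k$* if $k\le k_j$.

**Lemma 9.** There are functions $g_k$ and integers $u_k\ge0$, for $k\in\mathcal K$, such that:

- (a) on $Z$, the function $g_k$ is within $2^k$ of the sum of the blocks active at stage $k$;
- (b) $\sum_k4^ku_k\le11A_*^2\mathsf D$, where $\mathsf D=\max_j\log(4|Q_j|)$;
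- (c) $g_k$ is determined by $A_*$, the data $(Q_j,A_j,k_j)$ of the active blocks, and a list of $u_k$ elements of $\mathcal K\times Z\times\{\pm1,\pm i\}$. If $u_k=0$, then $g_k=0$.

For one block with $Q_1=\Lambda$, $\|c^1\|_2\le1$ and $A_1=A_*=2\sqrt s$, we may take $\mathsf D=\log(2+2N/s)$.

*Proof.* The atoms of block $j$ are the $4|Q_j|$ functions $\pm\phi_\nu,\pm i\phi_\nu$ with $\nu\in Q_j$. Write $f_{c^j}=A_j\mathbb E_{\chi\sim p_j}\chi$, where $p_j$ is a probability distribution on the atoms. To do so, give masses $|\operatorname{Re}c^j_\nu|/A_j$ and $|\operatorname{Im}c^j_\nu|/A_j$ to the appropriate atoms, and spread the remaining mass uniformly.

Maintain distributions $p_j'$, initially uniform, and let $g=\sum_{j\text{ active}}A_j\mathbb E_{\chi\sim p_j'}\chi$. The potential $\sum_jA_j\operatorname{KL}(p_j\|p_j')$ is nonnegative and is initially at most $A_*\mathsf D$. For the last assertion of the lemma, use
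$$\operatorname{KL}(p_1\|\text{uniform})\le\log(4N\|p_1\|_2^2)\le\log(2+2N/s).$$

Process the stages in decreasing order. At stage $k$, let $F$ be the sum of the active blocks. While some $z\in Z$ has $|F(z)-g(z)|>2^k$, choose $\zeta\in\{\pm1,\pm i\}$ with $\operatorname{Re}\zeta(F-g)(z)\ge2^{k-1}$. Update every active block by
$$p_j'(\chi)\leftarrow\text{const}\cdot p_j'(\chi)\exp\big(\beta\operatorname{Re}\zeta\chi(z)\big),\qquad\beta=2^{k-1}/A_*.$$
By Hoeffding's lemma, the potential drops by at least $\beta2^{k-1}-A_*\beta^2/2=4^k/(8A_*)$.

So each stage ends, and the numbers $n_k$ of updates satisfy $\sum4^kn_k\le8A_*^2\mathsf D$. Let $g_k$ be the function at the end of stage $k$, and put $u_k=\sum_{k'\ge k}n_{k'}$. Geometric summation gives (b). Recording the stage, $z$ and $\zeta$ of each update gives (c). ∎

## 6. Proof of Theorem 2

We first prove that (8) implies $\mathbb E\delta_s\le C\eta$.

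### Step 1: a finite population

Let $Z$ be a list of $m^{40}$ independent uniform points, with empirical measure $\mu$. We claim that with probability at least $1-m^{-2}$, for all $\|c\|_1\le\sqrt s$ and $t>0$,
$$\big|\mu|f_c|^2-\|f_c\|_2^2\big|\le1/m,\qquad\mu\{|f_c|>t+1/m\}\le\operatorname{vol}\{|f_c|>t\}+m^{-5}. \tag{11}$$

For the first bound, apply Hoeffding's inequality with accuracy $m^{-2}$ to the $N^2$ functions $\phi_\nu\bar\phi_{\nu'}$.

For the second, let $q=m^{20}$. Let $\mathcal N$ consist of $2\sqrt s$ times the averages of $q$ atoms, so $|\mathcal N|\le(4N)^q$. By the Dvoretzky–Kiefer–Wolfowitz inequality, the distribution functions of $|g|$ under $\mu$ and $\operatorname{vol}$ differ by at most $m^{-6}$ for all $g\in\mathcal N$, except with probability $2(4N)^qe^{-2m^{28}}$. For each $c$, sampling atoms gives $g\in\mathcal N$ with $\int|f_c-g|^2\,d(\mu+\operatorname{vol})\le8s/q$. Hence $|f_c-g|\le1/(2m)$ outside a set of $(\mu+\operatorname{vol})$-measure at most $4m^{-17}$. This proves (11).

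Fix $Z$ satisfying (11). Draw $m$ entries of $Z$ independently and uniformly, with empirical measure $\mu_m$.

### Step 2: a union bound

For integers $r,u\ge0$, let $\mathcal D(r,u)$ be the set of all functions determined as in Lemma 9(c) by the following data:

- a list of length $u$, thresholds in $\mathcal K$, and weights $A_*,A_j\in\{2i/\sqrt s:1\le i\le2s\}$;
- if $r=0$, a single block with index set $\Lambda$;
- if $r\ge1$, blocks with $Q_j\in\mathcal Q(r_j)$, $r_j\ge1$ and $\sum r_j=r$.

Call $h=rL+u\ell$ the *cost*. By (9), $|\mathcal D(r,u)|\le e^{Ch}$. Also $\mathcal D(0,0)=\{0\}$.

Choose $M=2^{k_0}\in[1/\eta,2/\eta)$. For a function $g$, an index $0\le j\le J$ and $v\in\{1/s,\dots,2\}$, define
$$\sigma=32\cdot2^j\sqrt v,\quad t_0=\frac{M^24^j}{36\sigma^2},\quad X=\min\big\{(|g|/\sigma-1)_+^2,\ 3\ell\big\},\quad Y=\tfrac12X\,1\{X>t_0\}. \tag{12}$$
Since $\eta_0$ is small, $t_0\ge1$.

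With probability at least $1-m^{-2}$, the following hold for all $r,u$, all $g\in\mathcal D(r,u)$, all $j,v$, and all sets $E=\{|g|>\lambda\}$ with $\lambda>0$:
$$|\mu_mE-\mu E|\le\eta\,\mu E+\frac{Ch}{\eta m}, \tag{13}$$
$$\mu E\le m^{-2}\ \Longrightarrow\ \mu_mE\le\frac{Ch}{\ell m}, \tag{14}$$
$$\mu_mY\le\mu(e^Y-1)+\frac{Ch}m. \tag{15}$$

These are trivial for $h=0$. Otherwise each single inequality fails with probability at most $2e^{-C'h}$, where $C'$ can be made as large as we wish by increasing $C$. For (13) this is Bernstein's inequality. For (14), use $\mathbb P(m\mu_mE\ge t)\le(m\mu E)^t\le m^{-t}$. For (15), use $\mathbb Ee^{m\mu_mY}\le\exp(m\mu(e^Y-1))$. Each $g$ has at most $m^{40}+1$ level sets on $Z$, and there are at most $m^2$ pairs $(j,v)$. Since $h\ge(r+u)\ell$, the union bound applies.

Work on this event. Fix any $f=f_c$ with $\|c\|_0\le s$ and $\|c\|_2\le1$. In Steps 3 and 4 we construct $o\ge0$ and functions $g_k$ of cost $h_k$ such that
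$$|f-g_k|\le2^{k+1}+o\ \text{ on }Z,\qquad\mu o^2+\mu_mo^2\le C\eta^2,\qquad\sum_{k\in\mathcal K}4^kh_k\le C\eta^4m. \tag{16}$$
If $m\ge\eta^{-6}s\ell\log(eN/s)$, this follows at once from the last assertion of Lemma 9, with one always active block and $o=0$. So assume $m\ge\eta^{-6}sL$.

### Step 3: pieces rarely exceed their height

Decompose $f=\sum f_j$ by Proposition 8, and put
$$o_j=(|f_j|-M2^j)_+,\qquad o=\sum_jo_j.$$
We show that
$$\mu o_j^2+\mu_mo_j^2\le C\eta^2v_j^2. \tag{17}$$
Since $\sum v_j\le2$, Minkowski's inequality then gives the middle bound in (16).

Fix $j$, put $v=v_j$, and take $\sigma,t_0$ from (12). Proposition 8(c) and (11) give
$$\mu\{|f_j|>\sigma\sqrt n\}\le2e^{-n}4^{-j}\qquad(n=1,\dots,3\ell). \tag{18}$$
In particular, $\lambda_*=\sigma\sqrt{3\ell}$ satisfies $\mu\{|f_j|>\lambda_*\}\le m^{-2}$.

*Moderate values.* Apply Lemma 9 to the single, always active block $f_j$, with index set $Q_j$ and weights $A_*=A_j=2\sqrt s\,v$. Take the stage with $\sigma/2<2^k\le\sigma$. We get $g$ with $|f_j-g|\le\sigma$ on $Z$. Since $\log(4|Q_j|)\le C\ell$, its cost satisfies
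$$h\le r_jL+Csv^2\ell^2/\sigma^2\le CsvL4^{-j}.$$

Form $X$ and $Y$ from this $g$. Suppose $M2^j<|f_j|\le6\lambda_*$ at a point of $Z$, and put $y=|f_j|/\sigma$. Then $y>6\sqrt{t_0}\ge6$, $|g|/\sigma-1\ge y-2\ge y/6$, and $3\ell\ge y^2/36$. So $X\ge y^2/36>t_0$. Consequently, on $Z$,
$$o_j^2\le72\sigma^2Y+|f_j|^21\{|f_j|>6\lambda_*\}. \tag{19}$$

Since $X\le\min\{|f_j|^2/\sigma^2,3\ell\}$, (18) gives $\mu\{X>t\}\le6e^{-t}4^{-j}$ for all $t\ge1$. Hence
$$\mu Y\le\mu(e^Y-1)\le12e^{-t_0/2}4^{-j}\le C\eta^2v4^{-j}.$$
By (15), the same bound holds for $\mu_mY$, with a larger $C$. So the first term in (19) has integral at most $C\eta^2v^2$ under both measures.

*Large values.* Since $|f_j|\le\sqrt s\,v$, the second term in (19) has $\mu$-integral at most $sv^2m^{-2}\le\eta^2v^2$.

For $\mu_m$, apply Lemma 9 to $f_j$ again, now with index set $\Lambda$. The resulting $g_k$ has cost $u_k\ell$. For $2^k\ge\lambda_*$, the set $E_k=\{|g_k|>2^{k+1}\}$ satisfies
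$$\{|f_j|>3\cdot2^k\}\subset E_k\subset\{|f_j|>\lambda_*\}\quad\text{on }Z.$$
So (14) gives $\mu_mE_k\le Cu_k/m$. Each point with $|f_j|>6\lambda_*$ has $3\cdot2^k<|f_j|\le6\cdot2^k$ for one such $k$. Therefore
$$\mu_m\big(|f_j|^21\{|f_j|>6\lambda_*\}\big)\le\frac Cm\sum_k4^ku_k\le\frac{Csv^2\log(4N)}m\le C\eta^2v^2.$$
This proves (17).

### Step 4: approximating the sum

Apply Lemma 9 to all the blocks $f_j$ together, with index sets $Q_j$, weights $A_j=2\sqrt s\,v_j$, $A_*=4\sqrt s$, and thresholds $k_j=j+k_0$.

The blocks inactive at stage $k$ have total modulus at most $\sum_{j<k-k_0}M2^j+o\le2^k+o$. This gives the first bound in (16).

The cost of $g_k$ is $h_k=\ell u_k+L\sum_{j\ge k-k_0}r_j$. Thus
$$\sum_k4^kh_k\le Cs\ell^2+CM^2L\sum_j4^jr_j\le C\eta^{-2}sL\le C\eta^4m.$$
This completes (16).

### Step 5: level sets

For $\eta\le\lambda\le\sqrt s$, define $k(\lambda)\in\mathcal K$ by $2^{k(\lambda)+1}\le\eta\lambda<2^{k(\lambda)+2}$. Put
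$$E_\lambda=\{|g_{k(\lambda)}|>\lambda\},\qquad\Theta=\int_\eta^{\sqrt s}2\lambda\,1_{E_\lambda}\,d\lambda.$$
By (16), a point of $Z$ belongs to $E_\lambda$ if $(1+\eta)\lambda<|f|-o$, and only if $(1-\eta)\lambda<|f|+o$. Since $|f|\le\sqrt s$, it follows that
$$\big|\sqrt\Theta-|f|\big|\le2(\eta|f|+o+\eta)\quad\text{on }Z. \tag{20}$$
By (13) and (16),
$$|\mu_m\Theta-\mu\Theta|\le\eta\,\mu\Theta+\frac C{\eta^3m}\sum_k4^kh_k\le\eta\,\mu\Theta+C\eta. \tag{21}$$

By (11), $\mu|f|^2\le2$. Then (20) and (21) show in turn that $\mu\Theta$, $\mu_m\Theta$ and $\mu_m|f|^2$ are at most $C$. Using (20) again, the integrals of $\Theta$ and $|f|^2$ differ by at most $C\eta$ under each measure. With (21) and (11), this gives
$$\big|\mu_m|f|^2-\|f\|_2^2\big|\le C\eta$$
for all admissible $c$ simultaneously.

### Step 6: conclusion

The $m$ indices drawn from $Z$ are distinct with probability at least $1/2$. Conditionally on this, and averaging over $Z$, the sampled points are independent and uniform on $\mathbb T^d$. Hence $\mathbb P(\delta_s>C\eta)\le4m^{-2}$. Since always $\delta_s\le s$, we get $\mathbb E\delta_s\le C\eta$.

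The functions $|f_c|^2$ take values in $[0,s]$ and have variance at most $s$. For such a class, the Talagrand–Bousquet inequality [Bou] states that, with probability at least $1-e^{-t}$,
$$\delta_s\le2\,\mathbb E\delta_s+C\big(\sqrt{st/m}+st/m\big).$$
Take $t=\log(1/\varepsilon)$, and let $\eta$ be a small multiple of $\delta$.

It remains to check (8). For $x\ge2$ and $p\in\{1,2\}$, the inequality $m\ge Cx\log^px$ implies $m\ge x\ell^p$. If $\log(2s)\le\log(eN/s)$, use $p=2$ and $x=2\eta^{-6}s$. Otherwise use $p=1$ and $x=\eta^{-6}s\log(eN/s)$. In both cases $\log^px\le C\eta^{-1}\log^p(2s)$, so $m\ge C\delta^{-7}sH(s,N)$ implies (8). ∎

## 7. Consequences

### Proof of Corollary 3

Take $d=1$ and $\Lambda=\{0,\dots,N-1\}$. For $k\ge0$ put
$$w_{\nu,k}=e^{-\pi}\sqrt{\frac{(2\pi)^k}{k!}}\,\Big(\frac\nu N\Big)^k,\qquad\alpha_k(x)=e^{-\pi}\sqrt{\frac{(2\pi)^k}{k!}}\,\big(-i\{Nx\}\big)^k,$$
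where $\{\cdot\}$ is the fractional part. Both sequences lie in the unit ball of $\ell^2$. Summing the exponential series gives $\phi_\nu(x)=e^{-2\pi}e(\nu\lfloor Nx\rfloor/N)$. The row index $\lfloor Nx\rfloor$ is uniform. Apply Theorem 2 with $e^{-4\pi}\delta$ in place of $\delta$. ∎

### Proof of Theorem 1

**Riesz bounds.** Let $v\in H^2$ have mean zero. Integration by parts and Poincaré's inequality give
$$a_0\|\nabla v\|_2^2\le\operatorname{Re}\langle\mathscr Lv,v\rangle\le\|\mathscr Lv\|_2\|\nabla v\|_2/(2\pi).$$
Since $\mathscr Lv=-a\Delta v-\nabla a\cdot\nabla v$, it follows that
$$a_0\|\Delta v\|_2\le\Big(1+\frac{\||\nabla a|\|_\infty}{2\pi a_0}\Big)\|\mathscr Lv\|_2\le\frac K{a_0}\|\mathscr Lv\|_2.$$
Together with $\|\nabla v\|_2\le\|\Delta v\|_2/(2\pi)$, this yields
$$\frac{a_0^2}K\|\Delta v\|_2\le\|\mathscr Lv\|_2\le K\|\Delta v\|_2. \tag{22}$$

**Restricted isometry.** We have
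$$\mathscr L\Psi_\nu=\Big(a-\frac i{2\pi}\nabla a\cdot\frac\nu{|\nu|^2}\Big)e_\nu.$$
So $\mathscr L\Psi_\nu/(\sqrt2K)$ is a modulated Fourier system, with vectors $(1,\nu/|\nu|^2)/\sqrt2$ and $(a,-i\nabla a/2\pi)/K$. Set
$$\alpha=\frac{a_0^2}{2K},\quad\beta=2K,\quad\kappa=\frac\beta\alpha,\quad B=4\kappa,\quad M=\lceil\kappa^2\log(2B^4)\rceil,\quad s'=64Ms.$$
Apply Theorem 2 with sparsity $\min\{s',N\}$ and $\delta=(a_0/K)^4/4$. Since $\|\Delta u_z\|_2=\|z\|_2$, (22) gives an event $\Omega$ of probability at least $1-\varepsilon$ on which
$$\alpha\|z\|_2\le\|Az\|_2\le\beta\|z\|_2\qquad(\|z\|_0\le s'). \tag{23}$$
The remaining arguments are standard. We include them because $\kappa$ need not be close to $1$.

**QCBP.** The vector $h=\hat c-c$ satisfies $\|Ah\|_2\le2\tau$ and $\|h\|_1\le2\sqrt s\|h\|_2+2\sigma_s(c)_1$. Split $h$ into blocks of $s'$ entries in decreasing order of modulus. The $\ell^2$ norms of all blocks after the first sum to at most $\|h\|_1/\sqrt{s'}$. So (23) gives
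$$\|h\|_2\le\frac{2\tau}\alpha+\frac{(1+\kappa)\|h\|_1}{\sqrt{s'}}\le\frac{2\tau}\alpha+\frac{\|h\|_1}{4\sqrt s}.$$
Hence $\|h\|_2\le4\tau/\alpha+\sigma_s(c)_1/\sqrt s$.

**OMP.** We follow the argument of Zhang [Zh]; see also [CDD]. Let $y$ be $2s$-sparse and put $\epsilon_y=\|b-Ay\|_2$. We show that after $8Ms$ steps,
$$\|\hat c-y\|_2\le6\epsilon_y/\alpha. \tag{24}$$

Let $S_k,z_k,r_k$ be the selected set, iterate and residual after $k$ steps. Let $\varrho$ be the largest modulus of the inner product of $r_k$ with a normalized column. Then $\|r_{k+1}\|_2^2\le\|r_k\|_2^2-\varrho^2$.

Suppose $z$ is supported in $\operatorname{supp}y$ and has at most $p\ge1$ nonzero entries outside $S_k$. Since $r_k$ is orthogonal to the selected columns,
$$\|r_k\|_2^2-\|b-Az\|_2^2\le2\varrho\beta\sqrt p\,\|z-z_k\|_2-\alpha^2\|z-z_k\|_2^2\le\kappa^2p\varrho^2.$$
Iterating, with $\gamma=1/(2B^4)$, gives
$$\|r_{k+Mp}\|_2^2\le\|b-Az\|_2^2+\gamma\|r_k\|_2^2. \tag{25}$$

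Divide the run into rounds. At the start of a round, at step $k$, let $t_j$ be the $\ell^2$ norm of $y$ outside $S_k$ after its $2^j-1$ largest entries there are deleted. Then $\|r_k\|_2\le\epsilon_y+\beta t_0$. If $t_0=0$, the residual is already at most $\epsilon_y$.

Otherwise let $i\ge1$ be least with $t_i\le t_{i-1}/B$. Then $t_{i-1}>0$, and $t_j\le B^{i-1-j}t_{i-1}$ for $0\le j\le i$. Apply (25) successively for $j=1,\dots,i$, with $p=2^j$ and with $z$ equal to $y$ minus its $j$th tail. After at most $4M2^{i-1}$ steps, the residual $r$ satisfies
$$\|r\|_2^2\le\sum_{j=0}^i\gamma^{i-j}(\epsilon_y+\beta t_j)^2\le4\epsilon_y^2+\frac{\alpha^2t_{i-1}^2}4.$$
If this round selected fewer than $2^{i-1}$ new indices of $\operatorname{supp}y$, then (23) gives $\alpha t_{i-1}\le\|r\|_2+\epsilon_y$, and hence $\|r\|_2\le5\epsilon_y$. Otherwise start another round.

Since $t_{i-1}>0$, at least $2^{i-1}$ indices of $\operatorname{supp}y$ were unselected at the start of the round. So all rounds, including the last, take at most $4M\cdot2s$ steps in total. Residual norms do not increase, and (23) now gives (24).

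Take $y$ to consist of the $2s$ largest entries of $c$. Splitting $c-y$ into blocks of size $s$ gives $\epsilon_y\le\tau+\beta\sigma_s(c)_1/\sqrt s$ and $\|c-y\|_2\le\sigma_s(c)_1/\sqrt s$.

**The error bounds.** With $C_1=8M$ and $C_2$ large, both decoders satisfy $\|\hat c-c\|_2\le E$. This gives (3), because $\|\Delta u_z\|_2=\|z\|_2$ and $\|u_z\|_2\le\|z\|_2/(4\pi^2)$.

For (4), apply (24) to a fixed minimizer $z$. By (22),
$$\mathbb E\epsilon_z^2=\|\mathscr L(u-u_z)\|_2^2\le K^2\|\Delta(u-u_z)\|_2^2,$$
and (4) follows from the triangle inequality. ∎

### Proof of Proposition 4

This is the standard width argument. The decoder must return $0$ on zero data. So every $c\in\ker A$ satisfies $\|c\|_2\le C_2\|c\|_1/\sqrt s$. The space $\ker A\cap\mathbb R^N$ has codimension at most $2m$.

The Garnaev–Gluskin theorem [FR, Chapter 10] states that a subspace of $\mathbb R^N$ of codimension at most $k<N$ contains a nonzero $c$ with
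$$\|c\|_2\ge c_0\min\Big\{1,\sqrt{\log(eN/k)/k}\Big\}\|c\|_1,$$
where $c_0>0$ is absolute. So for $s>(C_2/c_0)^2$, either $2m\ge N$ or $2m\ge(c_0/C_2)^2s\log(eN/2m)$. Each alternative implies $m\ge c(C_2)\,s\log(eN/s)$. ∎
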